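# Canonical singular solutions of the supercritical deformed Hermitian–Yang–Mills equation without stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a real $(1,1)$-class on a compact Kähler manifold contains a current of supercritical phase. We show that it contains a unique current of least phase. This current solves the deformed Hermitian–Yang–Mills (dHYM) equation, is smooth outside a proper analytic set, and is the least singular of all subsolutions. Its phase is given by a birational formula. No stability or semistability is assumed. In the boundary case, the whole family of approximate solutions studied by W. Sun converges at every point, and smoothly outside the analytic set, in all dimensions and for all supercritical phases.

## 1. Results

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$, and let $\alpha$ be a smooth closed real $(1,1)$-form. Write $dd^c=i\partial\bar\partial$ and $\alpha_u=\alpha+dd^cu$. For a real $(1,1)$-form $A$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ relative to $\omega$, put
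$$\vartheta_j=\operatorname{arccot}\lambda_j\in(0,\pi),\qquad Q(A)=\sum_{j\ge1}\vartheta_j,\qquad P(A)=\sum_{j\ge2}\vartheta_j .$$
For $\theta\in(0,\pi)$ put
$$G_p(A)=\operatorname{Re}(A+i\omega)^p-\cot\theta\,\operatorname{Im}(A+i\omega)^p,\qquad g(A)=G_n(A)/\omega^n .$$
The supercritical dHYM equation is $Q(\alpha_u)=\theta$.

Call $[\alpha]$ *semistable with phase $\theta$* if $\int_XG_n(\alpha)=0$ and, for every $t>0$, the class $[\alpha+t\omega]$ contains a smooth form with $P<\theta$. This is the boundary case.

### Previous results

When $\int_X G_n(\alpha)=0$, smooth solvability is equivalent to the existence of a smooth form in $[\alpha]$ with $P<\theta$ [CJY, Lin], and to numerical stability [Ch, CLT]. Beyond the stable case, the following is known.

* Sun [Sun] takes $\alpha=\chi+\tilde\chi$, where $P(\chi_v)\le\theta$ for some $v\in C^2$ and $[\tilde\chi]$ is nef and big. His main theorem gives pointwise convergence of a *subsequence* of the solutions of (1.2) below. It has an extra hypothesis when $n=3$ and $\theta>\pi/2$.
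* Murakami [Mu] proves existence and uniqueness of a non-pluripolar solution in the boundary case.
* Fu, Yau, Zhang and Zhang [FYZZ] obtain a bounded solution, smooth off finitely many divisors, when $[\alpha]$ contains a *smooth* form with $P\le\theta$.
* Fang and Ma [FM] prove smoothness off the null locus for the semistable $J$-equation. The preprint [H] identifies null loci with non-Kähler loci for semistable Hessian type equations. Relative $L^\infty$ estimates appear in [FM, DC].
* Datar, Mete and Song [DMS, Conjecture 1.12] predict a canonical singular dHYM solution in *unstable* classes, and confirm this on surfaces. The unstable $J$-equation is treated in [J].

I know of no general existence or regularity theorem for the unstable dHYM equation when $n\ge3$.

### The theorems

For a quasi-plurisubharmonic (quasi-psh) function $v$, the inequalities $Q(\alpha_v)\le\theta$ and $P(\alpha_v)\le\theta$ refer to the absolutely continuous part of $\alpha_v$, almost everywhere. Assume that
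$$Q(\alpha_v)\le\theta\quad\text{for some quasi-psh } v\text{ and some }\theta<\pi. \tag{1.1}$$
This condition is necessary for any supercritical solution to exist. Let $\theta_*$ be the infimum of such $\theta$. It is positive, because (1.1) implies $\alpha_v\ge\cot\theta\,\omega$.

A *subsolution* is a quasi-psh $v$ with $P(\alpha_v)\le\theta_*$. It is *strict* if $\operatorname{ess\,sup}P(\alpha_v)<\theta_*$. Let $Z$ be the set of points at which every strict subsolution has positive Lelong number.

An *admissible pair* consists of a modification $\varpi:Y\to X$, with $Y$ a Kähler manifold, and an effective $\mathbb R$-divisor $D$ on $Y$, such that $\varpi^*[\alpha]-\{D\}$ contains a smooth form $\beta$ with $\sup Q_{\varpi^*\omega}(\beta)<\pi$. The supremum is over the set where $\varpi^*\omega>0$.

**Theorem A.** *Assume (1.1).*

1. *There is exactly one quasi-psh function $\varphi$ with $\sup\varphi=0$ and $Q(\alpha_\varphi)\le\theta_*$.*
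2. *The set $Z$ is a proper analytic subset. On $X\setminus Z$ the function $\varphi$ is smooth, $Q(\alpha_\varphi)=\theta_*$, and $|dd^c\varphi|\le C\min\{1,\operatorname{dist}(\cdot,Z)\}^{-C}$. In particular, in the sense of non-pluripolar products,*
$$\operatorname{Re}\langle(\alpha_\varphi+i\omega)^n\rangle=\cot\theta_*\operatorname{Im}\langle(\alpha_\varphi+i\omega)^n\rangle\quad\text{on }X.$$
3. *There is $C$ such that $\varphi\ge v-\sup v-C$ for every subsolution $v$, strict or not. Thus $\varphi$ is bounded if and only if a bounded subsolution exists.*
4. *The number $\theta_*$ depends only on $[\alpha]$ and $[\omega]$, and*
$$\theta_*=\inf_{(\varpi,D)\ \mathrm{admissible}}\ \arg\int_Y\big(\varpi^*[\alpha]-\{D\}+i\varpi^*[\omega]\big)^n .$$

**Theorem B.** *Let $[\alpha]$ be semistable with phase $\theta\in(0,\pi)$. Then (1.1) holds and $\theta_*=\theta$. Let $f\ge0$ be smooth with $\int f\omega^n=\int\omega^n$, and put $c_t=\int G_n(\alpha+t\omega)/\int\omega^n$. For $t>0$ let $\varphi_t$ be the unique smooth solution of*
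$$g(\alpha_{\varphi_t}+t\omega)=c_tf,\qquad P(\alpha_{\varphi_t}+t\omega)<\theta,\qquad\sup\varphi_t=0. \tag{1.2}$$
*As $t\to0$, the whole family $\varphi_t$ converges to $\varphi$ in $L^1$, at every point of $X$, and in $C^\infty_{\rm loc}(X\setminus Z)$. For $t\le 1$,*
$$\varphi\le\varphi_t+C\|\varphi-\varphi_t\|_{L^1}^{1/(4n+2)}\quad\text{on }X.$$
*Sun's hypotheses imply semistability. Under them, $Z$ is disjoint from the ample locus of $[\tilde\chi]$.*

### What is new

Theorem B improves Sun's main theorem. It removes the subsequence, the restriction in dimension three and the decomposition of $\alpha$, and it adds smooth convergence. Theorem A(3) weakens the smooth subsolution needed for boundedness in [FYZZ] to a bounded one, which is optimal. In view of [H], I claim no priority for partial regularity in the semistable case.

The main advance is that Theorem A covers unstable classes in every dimension. For example, let $[\gamma]$ be big and not nef. For large $k$, the class $k[\gamma]$ satisfies (1.1) with $\theta_*<\pi/2$. It is not semistable, since otherwise $k[\gamma]-\cot\theta_*[\omega]$ would be nef.

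Theorem A thus gives a canonical solution of the kind predicted in [DMS]. As in [Mu], uniqueness is asserted only on the supercritical branch. The infimum in (4) is over the admissible pairs defined above.

The proof approximates $\alpha$ by *non-closed* forms $\alpha+h_k\omega$, with $h_k$ concentrated near an analytic set, and establishes estimates that tolerate the blow-up of the derivatives of $h_k$. It adapts the following known ideas:

* Demailly's Bergman kernel regularization [De];
* the Alexandrov–Bakelman–Pucci argument of Błocki and Székelyhidi, and the subsolution inequality of Guan and Székelyhidi (see [Sz]);
* Tsuji's singular barriers, and the Phong–Sturm device for absorbing torsion terms;
* the duality method of Lamari, Chiose and Popovici (see [Po]). A related Cauchy–Schwarz argument appears in [FYZZ].

## 2. Pointwise facts

Fix $\theta\in(0,\pi)$. The letter $F$ denotes either $P$ or $Q$. Both are nonincreasing in $A$, and $F(A)\le\theta$ implies $A\ge\cot\theta\,\omega$.

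The function $g$ is a symmetric polynomial in the eigenvalues, affine in each. Put
$$\delta=\theta-Q,\qquad a_j=\vartheta_j+\delta,\qquad\kappa=\Big(\sin\theta\prod_j\sin\vartheta_j\Big)^{-1}\ge1 .$$
Then $g$ and its eigenvalue derivatives are, for $j\ne k$,
$$g=\kappa\sin\delta,\quad g_j=\kappa\sin\vartheta_j\sin a_j,\quad g_{jk}=\kappa\sin\vartheta_j\sin\vartheta_k\sin(a_j+a_k-\delta). \tag{2.1}$$
Write $S=\sum_jg_j$. If $P=\theta$, then $\delta=-\vartheta_1$, so $g\le-1$.

If $P<\theta$, then $|\delta|<\theta$, and both $a_j$ and $a_j+a_k-\delta$ lie in $(0,\theta]$. So $g$ has the sign of $\delta$, and $g_j,g_{jk}>0$. Moreover,
$$g=g_j(\lambda_j-\cot a_j),\qquad g_j\ge\sin a_j,\qquad|\delta|\le\frac{\theta}{\sin\theta}|\sin\delta|\le\pi|g|\vartheta_1, \tag{2.2}$$
$$g_j=g_{1j}\big(\lambda_1-\cot(a_1+a_j-\delta)\big)\le g_{1j}(\lambda_1-\cot\theta)\qquad(j\ge2). \tag{2.3}$$

We use the following result of Chen [Ch, Lemma 5.6]. For $\theta<\Theta<\pi$, the set $\{P\le\theta,\ Q\le\Theta\}$ is convex. On it the function
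$$\frac{\operatorname{Re}\prod(\lambda_j+i)-b}{\operatorname{Im}\prod(\lambda_j+i)}$$
is concave if $b=0$, and also if $n\ge4$ and $b\ge-\epsilon_1$, where $\epsilon_1=\epsilon_1(n,\theta,\Theta)>0$. As usual, symmetric convexity statements pass from eigenvalues to Hermitian forms.

**Lemma 1.**

(a) *The set $\{F\le\theta\}$ is convex, and $\cot Q$ is concave on $\{Q<\pi\}$.*

(b) *We have $|F(A+s\omega)-F(A)|\le n|s|$. If $F(A)\le\theta$ and $0<s\le1$, then $F(A+s\omega)\le\theta-cs$, where $c=c(n,\theta)>0$.*

(c) *If $(1+\eta)^{-1}\omega\le\omega'\le(1+\eta)\omega$, then $|F_{\omega'}-F_\omega|\le n\eta$.*

(d) *There is $b_0>0$, with $4\pi(n+2)b_0\le1$, such that $K_b=\{P<\theta,\ g\ge b\}$ is convex for every $b\ge-b_0$. Also $K_0=\{Q\le\theta\}$.*

*Proof.* (a) For $Q$, this is Chen's lemma with $b=0$. By eigenvalue interlacing, $P(A)$ is the maximum of $Q(A|_H)$ over hyperplanes $H$, which gives the claim for $P$.

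(b) The function $\operatorname{arccot}$ is $1$-Lipschitz. For the second claim we may assume $F(A)\ge\theta/2$. Then $\vartheta_n\in[\theta/2n,\theta]$, so $\vartheta_n$ drops by at least $cs$.

(c) By min–max, each eigenvalue changes by a factor in $[(1+\eta)^{-1},1+\eta]$. Now use $|\lambda\operatorname{arccot}'\lambda|\le1$.

(d) By (2.2), $Q\le\theta+\pi^2b_0$ on $K_b$. If $n\ge4$ and $b_0$ is small, $K_b$ is therefore the set where Chen's function is at least $\cot\theta$.

If $n\le3$, append two eigenvalues $\cot\tau$ and replace $\theta$ by $\theta+2\tau<\pi$. This multiplies $g$ by a positive constant. When $\pi^2b_0<\tau$, it exhibits $K_b$ as an affine slice of the corresponding set in dimension $n+2$. ∎

**Lemma 2.** *Let $B\ge1$ and $0<\epsilon\le1$. There is $C$ with the following property. Let $A$ be diagonal, with $P(A)<\theta$, $-b_0\le g(A)\le B$ and $\mu:=\lambda_1-\cot\theta\ge C$. Then $S\ge1/C$, and:*

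(a) *If $P(A'-\epsilon\omega)\le\theta$, then $\sum g_j(A'_{j\bar j}-\lambda_j)\ge\epsilon S/4$.*

(b) *If $y\in\mathbb C^n$ and $|\sum g_jy_j|\le B$, then*
$$q(y):=-\sum_{j\ne k}g_{jk}y_j\bar y_k\ge\frac{g_1|y_1|^2}{\mu}-CS .$$

*Proof.* As $\mu\to\infty$, we have $\vartheta_1\to0$ and $\delta=O(\vartheta_1)$. So $\vartheta_n$ and $a_n$ stay in a compact subset of $(0,\pi)$. Hence $S\ge c\kappa$ and $g_1/S\to0$.

(a) The diagonal part of $A'$ is an average of unitary conjugates of $A'$. By Lemma 1, the vector $\nu$ with $\nu_j=A'_{j\bar j}-\epsilon/2$ therefore satisfies $P(\nu)\le\theta-c\epsilon$. The first two formulas in (2.2) do not depend on the ordering of the eigenvalues. They give $\nu+Ne_1\in K_B$ for some $N=N(n,\theta,\epsilon,B)$.

Convexity of $K_{g(A)}$ now gives $\sum g_j(\nu_j-\lambda_j)+Ng_1\ge0$. For large $\mu$ we have $Ng_1\le\epsilon S/4$, and (a) follows.

(b) If $\phi_j>0$ and $\sum\phi_j<\pi$, then
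$$\sum\cot\phi_j\,|z_j|^2\ge\cot\Big(\sum\phi_j\Big)\Big|\sum z_j\Big|^2. \tag{2.4}$$
For two terms, put $p_j=\cot\phi_j$, so that $p_1+p_2>0$. The inequality follows from
$$(p_1+p_2)(p_1|z_1|^2+p_2|z_2|^2)=p_1p_2|z_1+z_2|^2+|p_1z_1-p_2z_2|^2$$
and $\cot(\phi_1+\phi_2)=(p_1p_2-1)/(p_1+p_2)$. Induction gives the general case.

Put $x_j=y_j\sin\vartheta_j$, $\Sigma=\sum x_j\sin a_j$ and $\delta_-=\max(-\delta,0)$. Suppose first that $\Sigma=0$. By (2.1),
$$\frac q\kappa=\sum\sin(2a_j-\delta)|x_j|^2+\sin\delta\,\Big|\sum x_j\cos a_j\Big|^2\ge\sum\sin(2a_j)|x_j|^2-(|\delta|+n\delta_-)|x|^2 .$$
Let $\tau=(\pi-\theta)/2n$. For large $\mu$ we have $\sum(a_j+\tau)<\pi$. Apply (2.4) with $\phi_j=a_j+\tau$ and $z_j=x_j\sin a_j$. This gives
$$\sum\sin(2a_j)|x_j|^2\ge2\sum\big(\cot a_j-\cot(a_j+\tau)\big)|z_j|^2=\sum\frac{2|x_j|^2}{\cot a_j+\cot\tau}\ge(2-o(1))\,a_1|x|^2 .$$
Also $g_1|y_1|^2/(\kappa\mu)=(1+o(1))a_1|x_1|^2$. So on $\{\Sigma=0\}$ the Hermitian form $\tilde q(x)=(q-g_1|y_1|^2/\mu)/\kappa$ satisfies
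$$\tilde q(x)\ge\big(\vartheta_1-(n+2)\delta_--o(\vartheta_1)\big)|x|^2\ge\tfrac12\vartheta_1|x|^2 .$$
The last step uses $\delta_-\le\pi b_0\vartheta_1$.

In general $|\Sigma|\le B/\kappa\le B\vartheta_1$. Since $\sin a_n\ge c$, we can write $x=x'+x''$ with $\Sigma(x')=0$ and $|x''|\le C\vartheta_1$. The coefficients of $\tilde q$ are bounded, so
$$\tilde q(x)\ge\tfrac12\vartheta_1|x'|^2-C\vartheta_1|x'|-C\vartheta_1^2\ge-C'.$$
Finally, $\kappa\le CS$. ∎

## 3. Currents and their regularization

Let $\mathcal K_F$ be the set of real $(1,1)$-currents $T\ge\cot\theta\,\omega$, not necessarily closed, with $F(T_{ac})\le\theta$ almost everywhere. (Compare [FM, §2].) The singular part of such a current is positive.

**Lemma 3.** *In a coordinate chart, the mollifications of $T\in\mathcal K_F$ satisfy $F(T*\varrho_r)\le\theta+Cr$ for small $r$, locally uniformly and with $C$ independent of $T$. The set $\mathcal K_F$ is convex and weakly closed.*

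*Proof.* Freeze $\omega$ at the centre of the mollification. Lemma 1(c), Lemma 1(a) and positivity of the singular part give the inequality. For fixed $r$ it passes to weak limits. Since $T*\varrho_r\to T_{ac}$ almost everywhere, closedness follows. Convexity follows from Lemma 1(a). ∎

For an analytic set $E$, put $d_E=\min\{1,\operatorname{dist}(\cdot,E)\}$, with $d_\emptyset=1$. We say that a quasi-psh function $\psi$ has *analytic poles along* a proper analytic set $E$ if:

* $\psi$ is smooth off $E$, and $C\log d_E-C\le\psi\le c\log d_E+C$ for some $c,C>0$;
* on some Kähler modification, $dd^c\psi$ pulls back to a smooth form plus an effective $\mathbb R$-divisor.

We write $\widetilde\max$ for the regularized maximum with a parameter $\eta$, equal to $1$ unless stated otherwise. It ignores entries lying more than $2\eta$ below the largest, and commutes with adding a common function. Its $dd^c$ dominates a convex combination of the $dd^c$ of its entries.

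**Proposition 4.** *Let $v$ be quasi-psh with $F(\alpha_v)\le\theta$, and let $\theta<\theta'<\pi$. There is $\psi$ with analytic poles and $F(\alpha_\psi)\le\theta'$, such that $v$ has positive Lelong number at every pole of $\psi$.*

*Proof.* We apply Demailly's construction to $\alpha_v+L\omega$, where $L\ge|\cot\theta|+1$ is large.

Choose finitely many coordinate balls $U_i''\Subset U_i'\Subset U_i$ such that the $U''_i$ cover $X$, and $\omega$ is within a factor $1+L^{-2}$ of the Euclidean form $\omega_i$ on $U_i$. Let $dd^cp_i=\alpha+L\omega$ near $\overline U_i$, and put $\Phi_i=v+p_i$. Let $\mathsf K_i$ be the Bergman kernel, on the diagonal, of the holomorphic functions in $L^2(U_i,e^{-m\Phi_i})$. Set
$$\psi_i=m^{-1}\log\mathsf K_i-p_i.$$

*Step 1: the phase of $\psi_i$.* Fix $x$ with $\mathsf K_i(x)>0$, and translate it to the origin. Put $H=m^{-1}dd^c\log\mathsf K_i(x)$ and $M=(dd^c\Phi_i)_{ac}\ge\omega$. Let $k$ be the reproducing kernel at $x$, normalized to have norm one. Then $d\mathsf m=|k|^2e^{-m\Phi_i}dV$ is a probability measure.

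For a linear form $\ell\neq0$, the function $\bar\ell k$ is orthogonal to every holomorphic $f$ in the space, because $\ell f$ vanishes at $x$. So it is the minimal solution of $\bar\partial w=k\,d\bar\ell$. Hörmander's estimate gives
$$\|\ell k\|^2=\|\bar\ell k\|^2\le\frac1m\int|d\ell|_M^2\,d\mathsf m .$$
To justify the estimate for the singular weight, mollify $\Phi_i$ and take a weak limit of solutions. The inverse Hessians converge boundedly almost everywhere to $M^{-1}$.

On the other hand,
$$mH(\xi,\bar\xi)=\sup_{f(x)=0}\frac{|\partial_\xi f(x)|^2}{\mathsf K_i(x)\|f\|^2}\ge\frac{|\ell(\xi)|^2}{\|\ell k\|^2}.$$
Hence $H>0$ and $H^{-1}\le R:=\int M^{-1}d\mathsf m$ as matrices. Since $R^{-1}\ge2L-L^2R$, we obtain
$$H-L\ge\int(L-L^2M^{-1})\,d\mathsf m .$$

The integrand arises from $M-L$ by replacing each eigenvalue $\lambda>-L$ by $L\lambda/(L+\lambda)$. This preserves the sign of $\lambda$ and adds $1/L$ to $1/\lambda$, so it changes $\operatorname{arccot}\lambda$ by at most $1/L$. Also $L(\omega-\omega_i)=O(1/L)$. Lemma 1(a)–(c) therefore gives
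$$F(\alpha_{\psi_i})\le\theta+C_n/L$$
off the poles, with $C_n$ depending only on $n$. Fix $L$ with $\theta+C_n/L<\theta'$.

*Step 2: gluing.* On $\overline{U_i'}\cap\overline{U_j'}$ we have $\psi_i\le\psi_j+C_1/m$, with $C_1$ independent of $m$.

Indeed, on a ball of fixed radius about a point $x$ of this set, write $p_j-p_i=2\operatorname{Re}\mathsf q$ with $\mathsf q$ holomorphic. Given $f$ of norm one on $U_i$, cut off $fe^{m\mathsf q}$. Correct it by Hörmander's theorem on $U_j$ with weight $m\Phi_j+2n\log|z-x|+|z|^2$. The result is holomorphic, has the value $f(x)e^{m\mathsf q(x)}$ at $x$, and has norm bounded independently of $m$. This proves the inequality.

Choose smooth functions $\sigma_i\le0$, equal to $0$ on $U_i''$ and to $-1$ near $\partial U_i'$. With parameter $1/m$, put
$$\psi(x)=\widetilde\max\big\{\psi_i(x)+(C_1+3)\sigma_i(x)/m\ :\ x\in U_i'\big\}.$$
The $i$-th entry is ignored near $\partial U_i'$. So $\psi$ is quasi-psh and smooth off its poles, and $F(\alpha_\psi)\le\theta'$ for large $m$.

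*Step 3: the poles.* By Nadel's theorem, an orthonormal basis of the Bergman space generates the coherent ideal $\mathcal J=\{f:|f|^2e^{-mv}\in L^1_{\rm loc}\}$. On a log resolution of $\mathcal J$, each $\mathsf K_i$ is therefore $|s|^2$ times a smooth positive function, where $s$ locally generates the pulled-back ideal. With the Łojasiewicz inequality, this shows that $\psi$ has analytic poles along $V(\mathcal J)$. By Skoda's theorem, $v$ has positive Lelong number on $V(\mathcal J)$. ∎

If $u$ is smooth, then $\alpha_u\ge\alpha_\psi$ at a maximum point of $\psi-u$. So Proposition 4 implies, under (1.1),
$$\min_XQ(\alpha_u)\le\theta_*\qquad\text{for every smooth }u. \tag{3.1}$$

## 4. A priori estimates

Let $\beta$ be a smooth real $(1,1)$-form, **not necessarily closed**. A *barrier* for $\beta$ with *margin* $\epsilon\in(0,1]$ is a function $\psi\le0$, with analytic poles along some $E$, such that $P(\beta_\psi-\epsilon\omega)\le\theta$.

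In this section we fix such a barrier. We consider smooth functions $u,h$ with
$$\sup u=0,\quad0\le h\le B,\quad A:=\beta_u+h\omega,\quad P(A)<\theta,\quad g(A)\le B, \tag{4.1}$$
and assume $\|\beta\|_{C^2}\le B$. Constants depend only on $X,\omega,\theta,\psi,\epsilon,B$.

Since $dd^cu\ge-C\omega$, the uniform Skoda estimate of Hörmander and Tian gives
$$\int_X(e^{-cu}+e^{-c\psi})\,\omega^n\le C. \tag{4.2}$$

**Proposition 5.** *For every quasi-psh $v\le0$ with $P(\beta_v)\le\theta$,*
$$\sup(v-u)\le C\|(v-u)_+\|_{L^1}^{1/(4n+2)}\le C' .$$

*Proof.* For $0<s\le1$, put $v_s=(1-s)v+s\psi$ and $m(s)=\max(v_s-u)$. By convexity, $P(\beta_{v_s}-s\epsilon\omega)\le\theta$.

*Step 1: the set $W_s=\{v_s-u\ge m(s)-s\}$ has volume at least $cs^{4n}$.*

Take a coordinate unit ball, from a uniform family, centred at a maximum point of $v_s-u$. By Lemmas 1(b) and 3, mollification gives smooth functions $v_{s,r}$ on the closed ball, decreasing to $v_s$ as $r\to0$, with $P(\beta_{v_{s,r}}-\frac12s\epsilon\omega)\le\theta$.

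Choose $a=c_1s\le s$ with $a\,dd^c|z|^2\le\frac14s\epsilon\omega$, and put
$$w=u-v_{s,r}+m(s)+a|z|^2 .$$
Then $w(0)\le0$. Since $\max(v_{s,r}-u)$ decreases to $m(s)$, we have $w\ge a/2$ on the boundary for small $r$. Minimizing $w$ minus linear functions shows that the gradient image of
$$\Gamma=\{w\le a/2,\ D^2w\ge0\}$$
contains the open ball of radius $a/2$. Thus $\int_\Gamma\det D^2w\ge cs^{2n}$.

On $\Gamma$ we have $A\ge\beta_{v_{s,r}}-\frac14s\epsilon\omega$, so $a_1=\theta-P(A)\ge cs$. By (2.2), $\lambda_1\le(B+1)/\sin a_1\le C/s$. Since $\beta_{v_{s,r}}\ge\cot\theta\,\omega$, it follows that $\Delta w\le C/s$ on $\Gamma$. Hence $\det D^2w\le Cs^{-2n}$ there, and $|\Gamma|\ge cs^{4n}$.

Finally, $\Gamma\subset\{v_{s,r}-u\ge m(s)-s\}$. These sets decrease to a subset of $W_s$ as $r\to0$.

*Step 2: iteration in $s$.* Put $l(s)=\log(2/s)$. By (4.2), for a large constant $C$ the set
$$W_s'=W_s\cap\{\psi\ge-Cl(s)\}\cap\{u\ge-Cl(s)\}$$
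still has volume at least $cs^{4n}$.

Let $s\le\frac12$. At a point of $W_s'$ we have $v_{2s}=v_s+s(\psi-v)\ge v_s-Csl(s)$. Hence
$$m(s)\le m(2s)+Csl(s).$$
Summing gives $m(2^{-j}s)\le m(s)+Csl(s)$ for all $j$ and all $s\le1$. Letting $j\to\infty$ gives $v-u\le m(s)+Csl(s)$ off $E$. As $v$ is quasi-psh, this holds everywhere.

On $W_s'$ we also have
$$m(s)-s\le(1-s)(v-u)-su\le(v-u)_++Csl(s).$$
Put $I=\|(v-u)_+\|_{L^1}\le\|u\|_{L^1}\le C$. Averaging over $W_s'$ yields
$$\sup(v-u)\le Csl(s)+Cs^{-4n}I .$$
Take $s=\min\{1,I^{1/(4n+1)}\}$, or let $s\to0$ if $I=0$. ∎

For small $\sigma>0$, the form
$$\beta_{(1-\sigma)\psi}=(1-\sigma)(\beta_\psi-\epsilon\omega)+\sigma\big(\beta+\sigma^{-1}(1-\sigma)\epsilon\omega\big)$$
has $P\le\theta$ by convexity. Proposition 5 therefore gives
$$u\ge(1-\sigma)\psi-C. \tag{4.3}$$

**Proposition 6.** *Assume in addition that $b=g(A)$ satisfies $b\ge-b_0$ and $\|b\|_{C^2}\le B$, and that*
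$$|\nabla h|^2+|\nabla^2h|\le Bd_E^{-2}.$$
*Then $|dd^cu|\le Cd_E^{-C}$.*

*Proof.* By (4.3), we can choose $C_0$ so that $w=u-\psi+C_0$ satisfies $w\ge1+c\log(1/d_E)$. So $e^{Nw}\ge w^2d_E^{-2}$ for all large $N$.

Put $\mu=\lambda_1-\cot\theta>0$. The function
$$\mathcal H=\log\mu-Nw-\log w$$
attains its maximum at a point $x_0\notin E$. We claim that $\mu\le Me^{Nw}$ at $x_0$, for suitable uniform $N$ and $M$. This gives $\mathcal H\le\log M$ everywhere. The proposition follows, because $w\le C_0-\psi$.

Suppose instead that $\mu>Me^{Nw}$ at $x_0$. Then $\mu\ge Mw^2d_E^{-2}$, and Lemma 2 applies if $M$ is large.

Take normal coordinates at $x_0$ that diagonalize $A$. In $\mathcal H$, replace $\lambda_1$ by the smooth function $A_{1\bar1}/\omega_{1\bar1}\le\lambda_1$. The point $x_0$ remains a maximum. Put $\mathcal L=\sum g_j\partial_j\partial_{\bar j}$ and $y_j=\partial_1A_{j\bar j}$. Differentiating $g(A)=b$ gives $\sum g_jy_j=\partial_1b$ and
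$$\sum g_j\partial_1\partial_{\bar1}A_{j\bar j}=\partial_1\partial_{\bar1}b+\sum_{j\ne k}g_{jk}|\partial_1A_{j\bar k}|^2+q(y)+O(\mu S).$$
Since $A=\beta+h\omega+dd^cu$, we have
$$\partial_1A_{j\bar1}=\partial_jA_{1\bar1}+O(d_E^{-1}),\qquad\partial_1\partial_{\bar1}A_{j\bar j}=\partial_j\partial_{\bar j}A_{1\bar1}+O(d_E^{-2}).$$
Using $d_E^{-2}\le\mu$, we obtain
$$\mathcal L\log\mu\ge\frac1\mu\Big(\sum_{j\ge2}g_{1j}|\partial_1A_{j\bar1}|^2+q(y)\Big)-\frac1{\mu^2}\sum_jg_j|\partial_jA_{1\bar1}|^2-CS .$$
Here and below, $C$ is independent of $N$ and $M$. By Lemma 2(b) and (2.3),
$$\mathcal L\log\mu\ge\frac1{\mu^2}\sum_{j\ge2}g_j\big(|\partial_1A_{j\bar1}|^2-|\partial_jA_{1\bar1}|^2\big)-CS\ge-\frac{C}{d_E\mu^2}\sum_jg_j|\partial_jA_{1\bar1}|-CS .$$
At the maximum, $\partial_jA_{1\bar1}=\mu(N+1/w)\partial_jw$. Young's inequality and $w^2d_E^{-2}\le\mu$ give
$$\mathcal L\log\mu\ge-\frac1{w^2}\sum g_j|\partial_jw|^2-\frac{C(N+1)^2}{\mu}S-CS .$$

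Since $-dd^cw\ge\beta_\psi-A$, Lemma 2(a) gives
$$\mathcal L(-Nw-\log w)\ge\frac{N\epsilon}4S+\frac1{w^2}\sum g_j|\partial_jw|^2 .$$
Adding the last two inequalities yields $0\ge N\epsilon/4-C-C(N+1)^2/M$. This is false if we choose first $N$ and then $M$ large. ∎

**Higher derivatives.** For $b\ge-b_0$, put $\mathcal F(A,b)=\max\{s:A-s\omega\in K_b\}$. This function is concave in $A$ by Lemma 1(d). By the implicit function theorem it is smooth, and its derivative in $A$ is positive definite. Our equation reads $\mathcal F(A,b(x))=0$.

For such equations, local bounds on $u$ and $dd^cu$ give interior $C^{2,\gamma}$ bounds, by the Evans–Krylov theorem in the form of [TWWY, Theorem 1.2]. Schauder theory then gives interior bounds for all derivatives of $u$, on any open subset of $X\setminus E$ where $\beta,h,b$ are bounded in $C^\infty$.

## 5. Smooth problems with non-closed background

**Lemma 7.** *Let $\beta$ be a smooth real $(1,1)$-form with $P(\beta_{\underline u})<\theta$ for some smooth $\underline u$. Let $b\ge-b_0$ be smooth, and choose $c_0>0$ with $\beta+c_0\omega\in K_{\max b}$ at every point. Then there are a smooth $u$ with $\sup u=0$ and a constant $c\in[0,c_0]$ such that $A=\beta_u+c\omega$ satisfies*
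$$P(A)<\theta,\qquad g(A)\ge b,\qquad\text{and}\quad g(A)\equiv b\ \text{ if }c>0 .$$

*Proof.* Put $b^s=(1-s)g(\beta+c_0\omega)+sb\ge b$. Consider the equation $g(\beta_u+c\omega)=b^s$, with $P<\theta$, for the pair $(u,c)$. Let $J$ be the set of $s\in[0,1]$ for which there is a solution with $c>0$. Then $0\in J$.

The linearization is $(\dot u,\dot c)\mapsto\mathcal L\dot u+\dot cS$. As a map $(C^{2,\gamma}/\mathbb R)\times\mathbb R\to C^\gamma$ it has index zero, and it is injective by the maximum principle. So $J$ is open.

At a minimum of $u$ we have $A\ge\beta+c\omega$. Since $b^s\le g(\beta+c_0\omega)$, this forces $c\le c_0$. Section 4, with $E=\emptyset$ and $h=c$, then gives uniform $C^\infty$ bounds. The condition $P<\theta$ survives limits, because $g\ge-b_0>-1$.

So either $1\in J$, or at some boundary point of $J$ there is a solution with $c=0$. Either case proves the lemma. ∎

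If $\beta$ is closed, then $c\mapsto\int G_n(\beta+c\omega)$ is strictly increasing for $c\ge0$, as one sees by computing with $\beta_{\underline u}$. Integrating the conclusion of Lemma 7 then recovers a known result [Ch, Lin]:

**Corollary 8.** *If moreover $\beta$ is closed and $\int b\,\omega^n=\int G_n(\beta)$, then $g(\beta_u)=b$ has a smooth solution with $P(\beta_u)<\theta$.*

**Cutoffs.** Fix $\Lambda\ge1$ with $Q(\alpha+(\Lambda-1)\omega)<\theta$. Let $|t|\le1$, and let $\psi$ be a barrier for $\alpha+t\omega$ with poles along $E$. For large $k$, choose smooth functions $0\le h_k\le\Lambda$ with
$$h_k=\Lambda\ \text{ on }\{d_E\le1/k\},\qquad h_k=0\ \text{ on }\{d_E\ge2/k\},\qquad|\nabla h_k|^2+|\nabla^2h_k|\le Ck^2 .$$
If $E=\emptyset$, take $h_k=0$. These functions satisfy the hypothesis of Proposition 6 uniformly in $k$, and they tend to $0$ in $L^1$.

For large $M_k$, the smooth function $\psi_k=\widetilde\max(\psi,-M_k)$ equals $\psi$ near $\{d_E\ge1/k\}$. By convexity, $P(\alpha_{\psi_k}+(t+h_k)\omega)<\theta$ on $X$. Thus **Lemma 7 applies to $\beta=\alpha+(t+h_k)\omega$**, with $c_0$ independent of $k$.

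## 6. Existence of a barrier

**Proposition 9.** *If $Q(\alpha_v)\le\theta$ for some quasi-psh $v$, then $\alpha$ has a barrier at the same phase $\theta$.*

*Proof.* *Step 1.* Fix $t\in(0,1]$ and a smooth function $b\ge-b_0$ with $\int b\,\omega^n<0$. By Lemma 1(b) and Proposition 4, there is $\psi\le0$ with analytic poles along some $E$ and $\sup Q(\alpha_\psi+t\omega)<\theta$. It is a barrier for $\alpha+t\omega$. Lemma 7 gives $u_k$, $c_k$ and
$$A_k=\alpha_{u_k}+(t+h_k+c_k)\omega,\qquad P(A_k)<\theta,\qquad g(A_k)\ge b .$$

We claim that $c_k=0$ for all large $k$. Otherwise $g(A_k)=b$ along a subsequence. Along it, (4.3) gives $u_k\ge(1-\sigma)\psi-C$ uniformly.

For fixed $j$, put $w=\widetilde\max(u_k,\psi+j)$ and $A'=A_k+dd^c(w-u_k)$. The function $w-u_k$ is supported in $\{\sigma\psi\ge-C-j-2\}$, a compact subset of $X\setminus E$ independent of $k$. For large $k$, the function $h_k$ vanishes near this set, so $A_k$ is closed there. By Stokes' theorem,
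$$\int g(A')\,\omega^n=\int g(A_k)\,\omega^n=\int b\,\omega^n .$$
Convexity of $K_{-b_0}$ gives $g(A')\ge-b_0$ everywhere. On $\{\psi>2-j\}$ we have $w=\psi+j$, so $g(A')\ge0$ there. Hence
$$\int b\,\omega^n\ge-b_0\int_{\{\psi\le2-j\}}\omega^n .$$
This is false for large $j$, which proves the claim.

*Step 2.* We show that there is $\epsilon>0$ such that every smooth, strictly positive, $dd^c$-closed $(n-1,n-1)$-form $\Omega$ satisfies
$$\int(\alpha-\epsilon\omega)\wedge\Omega\ge\inf_{T\in\mathcal K_P}\int T\wedge\Omega. \tag{6.1}$$

Normalize $\Omega$ so that $\int\omega\wedge\Omega=V:=\int\omega^n$. Put $e=\omega\wedge\Omega/\omega^n$, and apply Step 1 with $b=b_0(e/2-1)$.

For large $k$, define a continuous function $s>0$ by $P(A_k-s\omega)=\theta$. Since the mixed second derivatives of $g$ are positive on $\{P<\theta\}$,
$$\tfrac12b_0e\le b+1\le g(A_k)-g(A_k-s\omega)\le s\,S(A_k).$$
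Put $C_1=\Lambda+|\cot\theta|+2$. Then $\alpha_{u_k}+C_1\omega\ge A_k+(|\cot\theta|+1)\omega\ge\omega$. So (2.1) gives
$$S(A_k)\,\omega^n\le C(\alpha_{u_k}+C_1\omega)^{n-1}\wedge\omega .$$
Thus $\int S(A_k)\omega^n\le C_2$, with $C_2$ independent of $t$, $k$ and $\Omega$. By Cauchy–Schwarz,
$$\int s\,\omega\wedge\Omega\ge\frac{b_0}2\int\frac{e^2}{S(A_k)}\,\omega^n\ge\frac{b_0V^2}{2C_2}=:\epsilon V .$$
Since $A_k-s\omega\in\mathcal K_P$ and $dd^c\Omega=0$,
$$\int\big(\alpha+(t+h_k)\omega\big)\wedge\Omega=\int A_k\wedge\Omega\ge\inf_{T\in\mathcal K_P}\int T\wedge\Omega+\epsilon V .$$
Letting $k\to\infty$ and then $t\to0$ proves (6.1).

*Step 3.* The convex set $\mathcal K_P+dd^c\mathcal D'(X,\mathbb R)$ is weakly closed. Indeed, if a net $T_\nu+dd^cu_\nu$ converges, pairing with $\omega^{n-1}$ eventually bounds the masses of the positive currents $T_\nu-\cot\theta\,\omega$. A subnet of $T_\nu$ then converges in $\mathcal K_P$, by Lemma 3. The image of $dd^c$ is closed by the $dd^c$-lemma.

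Suppose $\alpha-\epsilon\omega$ is not in this set. By Hahn–Banach, there is a smooth real form $\Omega$ whose pairing with $\alpha-\epsilon\omega$ is strictly less than its infimum on the set. The set is stable under adding $dd^c$-exact currents and positive currents, so $dd^c\Omega=0$ and $\Omega\ge0$.

The strict inequality persists for $\Omega+\eta\omega^{n-1}$ with small $\eta>0$, because $\int T\wedge\omega^{n-1}\ge V\cot\theta$ on $\mathcal K_P$. This contradicts (6.1).

So $P(\alpha_{v'}-\epsilon\omega)\le\theta$ for some quasi-psh $v'$. Lemma 1(b) and Proposition 4 now give a barrier. ∎

## 7. Proof of Theorem A(1)–(3)

Take $\theta=\theta_*$. By compactness of normalized quasi-psh functions and Lemma 3, the infimum defining $\theta_*$ is attained. So barriers for $\alpha$ exist, by Proposition 9.

**The set $Z$.** By the descending chain condition for analytic sets, there is a barrier $\psi$ whose pole set $E$ is minimal. Clearly $Z\subset E$.

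Suppose $x\in E\setminus Z$. Proposition 4 gives a barrier $\psi'$ with pole set $E'\not\ni x$. Then $\widetilde\max(\psi,\psi')$ is a strict subsolution, locally bounded off $E\cap E'$. Applying Proposition 4 to it contradicts minimality. Hence $Z=E$ is a proper analytic subset. Denote the margin of $\psi$ by $2\epsilon$.

**Existence and regularity.** Apply Lemma 7 to $\alpha+(h_k-\epsilon)\omega$ with $b=0$, and put $t_k=c_k-\epsilon$. We obtain
$$Q\big(\alpha_{u_k}+(h_k+t_k)\omega\big)\le\theta_*, \tag{7.1}$$
with equality everywhere if $t_k>-\epsilon$.

Pass to a subsequence with $u_k\to\varphi$ in $L^1$ and $t_k\to t_\infty$. Then $\sup\varphi=0$, and $Q(\alpha_\varphi+t_\infty\omega)\le\theta_*$ by Lemma 3. Lemma 1(b) and the definition of $\theta_*$ force $t_\infty\ge0$. So equality holds in (7.1) for large $k$.

If such a $k$ had $t_k>0$, then $Q(\alpha_{u_k})>\theta_*$ everywhere, contrary to (3.1). Hence $t_k\le0$ for large $k$, and $t_k\to0$.

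Now apply Section 4 with $\beta=\alpha+t_k\omega$, $h=h_k$ and margin $\epsilon$. The constants are independent of $k$, and $h_k$ eventually vanishes on each compact subset of $X\setminus Z$. Thus $u_k\to\varphi$ in $C^\infty_{\rm loc}(X\setminus Z)$. On $X\setminus Z$ we obtain $Q(\alpha_\varphi)=\theta_*$ and $|dd^c\varphi|\le Cd_Z^{-C}$. Non-pluripolar products put no mass on $Z$, so (2) follows.

**Minimal singularities.** Let $v\le0$ be a subsolution, and put $s_k=|t_k|/(2\epsilon)$. The function $v^k=(1-s_k)v+s_k\psi$ satisfies $P(\alpha_{v^k}+t_k\omega)\le\theta_*$. Proposition 5 gives $u_k\ge v^k-C$, with $C$ independent of $v$ and $k$. In the limit, $\varphi\ge v-C$ off $Z$, and hence everywhere. Since $\varphi$ is itself a subsolution, this proves (3).

**Uniqueness.** On $X\setminus Z$, the form $\Xi=nG_{n-1}(\alpha_\varphi)$ is smooth, closed and strictly positive. In a frame diagonalizing $\alpha_\varphi$, every $(1,1)$-form $\gamma$ satisfies $\gamma\wedge\Xi=\sum g_j\gamma_{j\bar j}\,\omega^n$.

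By (4.3), for large $C$ the function $\rho=\varphi-\psi+C\ge0$ is a smooth exhaustion of $X\setminus Z$. We have
$$dd^c\rho\wedge\Xi=(\alpha_\varphi-\alpha_\psi)\wedge\Xi\le C\omega^n .$$
Where $\lambda_1(\alpha_\varphi)$ is large, this follows from Lemma 2(a). Elsewhere it follows from $\alpha_\psi\ge\cot\theta_*\,\omega$.

The functions $\zeta_j=(1-\rho/j)_+$ have compact support in $X\setminus Z$ and increase to $1$. Integration by parts gives
$$\int i\partial\zeta_j\wedge\bar\partial\zeta_j\wedge\Xi=\frac1j\int\zeta_j\,dd^c\rho\wedge\Xi\le\frac Cj .$$

Now let $v$ be quasi-psh with $Q(\alpha_v)\le\theta_*$. Convexity of $K_0$ and positivity of the singular part of $\alpha_v$ give $dd^c(v-\varphi)\wedge\Xi\ge0$ on $X\setminus Z$.

By (3), the function $W=e^{v-\varphi}$ is bounded. It is a subsolution of the same linear elliptic operator, and so lies in $W^{1,2}_{\rm loc}$. Caccioppoli's inequality gives
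$$\int\zeta_j^2\,i\partial W\wedge\bar\partial W\wedge\Xi\le4\int W^2\,i\partial\zeta_j\wedge\bar\partial\zeta_j\wedge\Xi\longrightarrow0 .$$
Since $X\setminus Z$ is connected, $v-\varphi$ is constant. This proves (1). ∎

## 8. Proof of Theorem A(4)

**Lemma 10.** *If $Q(\alpha)<\pi$ everywhere, then $\theta_*\le\hat\theta:=\arg\int(\alpha+i\omega)^n\in(0,\pi)$.*

*Proof.* By [FYZ, Theorem 1.2 and Lemma 3.2], the flow
$$\dot u_t=\cot Q(\alpha_{u_t})-\cot\hat\theta,\qquad u_0=0,$$
has a smooth solution for all $t\ge0$, and $Q(\alpha_{u_t})\le\max Q(\alpha)$. In particular $dd^cu_t\ge-C\omega$.

The functional
$$\mathcal I(u)=\int_0^1\!\int_Xu\operatorname{Im}(\alpha_{su}+i\omega)^n\,ds$$
has first variation $\int\dot u\operatorname{Im}(\alpha_u+i\omega)^n$, which vanishes along the flow. So $\mathcal I(u_t)=0$. The measures in $\mathcal I(u_t)$ are positive, because $\{Q<\pi\}$ is convex. Hence $\sup u_t\ge0$, and therefore $\|(u_t)_-\|_{L^1}\le C$.

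Put $v_T=T^{-1}\int_0^Tu_t\,dt$ and $e_T=(u_T)_-/T$. Concavity gives $\cot Q(\alpha_{v_T})\ge\cot\hat\theta-e_T$. On $\{Q<\pi\}$ we have $\sin Q\le\sum\sin\vartheta_j$, so
$$\frac d{ds}\cot Q(A+s\omega)=\frac{\sum\sin^2\vartheta_j}{\sin^2Q}\ge\frac1n .$$
Hence $Q(\alpha_{v_T}+ne_T\omega)\le\hat\theta$. As $T\to\infty$, $e_T\to0$ in $L^1$. By Lemma 3, any cluster point $v$ of $v_T-\sup v_T$ satisfies $Q(\alpha_v)\le\hat\theta$. ∎

**The formula.** For $\theta_*<\theta'<\pi$, Proposition 4 gives an admissible pair with $Q_{\varpi^*\omega}(\beta)\le\theta'$. The integrand $(\beta+i\varpi^*\omega)^n$ has argument in $(0,\theta']$ almost everywhere, and so does its integral. The infimum in (4) is therefore at most $\theta_*$.

Conversely, let $(\varpi,D)$ be admissible, with smooth form $\beta$, and let $\hat\theta$ be the argument of its intersection number. Fix a Kähler form $\omega_Y$, and a constant $K$ with $\sup Q_{\varpi^*\omega}(\beta)+n\operatorname{arccot}K<\pi$. Put
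$$\omega_\eta=\varpi^*\omega+\eta\omega_Y,\qquad\beta^\eta=\beta+K\eta\omega_Y .$$
By min–max, $\lambda_j(\beta^\eta;\omega_\eta)\ge\min\{\lambda_j(\beta;\varpi^*\omega),K\}$ on a dense open set. So $Q_{\omega_\eta}(\beta^\eta)<\pi$ on $Y$.

Lemma 10, applied on $Y$, gives currents $T_\eta\in[\beta^\eta]$ with $Q_{\omega_\eta}(T_\eta)\le\hat\theta_\eta$ and $T_\eta\ge\cot\hat\theta_\eta\,\omega_\eta$. Here $\hat\theta_\eta\to\hat\theta$ as $\eta\to0$.

A weak limit $T\in[\beta]$ satisfies $T\ge\cot\hat\theta\,\varpi^*\omega$. It also satisfies $Q_{\varpi^*\omega}(T)\le\hat\theta$, by Lemmas 1(c) and 3 applied locally where $\varpi^*\omega>0$. Then $\varpi_*(T+[D])$ lies in $[\alpha]$, dominates $\cot\hat\theta\,\omega$, and has $Q\le\hat\theta$. Hence $\theta_*\le\hat\theta$.

**Independence of the metric.** We use Chen's uniform criterion ([Ch, Theorem 1.7 and §5], in the form applied in [FYZZ, §3]). Let $\gamma$ be a closed form on a compact Kähler manifold. Suppose there is $c>0$ such that
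$$\int_VG_p(\gamma+t\omega)\ge c\int_V\omega^p$$
for all $t\ge0$ and all subvarieties $V$ of each dimension $1\le p\le n$. Then $[\gamma]$ contains a smooth form with $P<\theta$.

By interlacing and (2.1), the pair $(\beta^\eta,\omega_\eta)$ satisfies this hypothesis for any $\theta\in(\max Q_{\omega_\eta}(\beta^\eta),\pi)$. The hypothesis is cohomological. So it also holds for $\omega'_\eta=\varpi^*\omega'+\eta\omega_Y$, where $\omega'$ is any Kähler form in $[\omega]$.

The criterion and Corollary 8, with a positive constant $b$, give a smooth form in $[\beta^\eta]$ with $Q_{\omega'_\eta}<\pi$. The preceding argument then shows that (1.1) holds for $\omega'$, with $\theta_*(\omega')\le\hat\theta$. Taking the infimum gives $\theta_*(\omega')\le\theta_*(\omega)$. Equality follows by symmetry. ∎

## 9. Proof of Theorem B

By semistability, $c_t$ is strictly increasing for $t>0$, and it tends to $0$ as $t\to0$. So $c_t>0$, and Corollary 8 gives $\varphi_t$. It is unique by the strong maximum principle, since $g$ is elliptic on the convex set $\{P<\theta\}$.

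As $c_tf\ge0$, we have $Q(\alpha_{\varphi_t}+t\omega)\le\theta$. By Lemma 3, every $L^1$ cluster point $u$ of $\varphi_t$ as $t\to0$ satisfies $Q(\alpha_u)\le\theta$. So (1.1) holds and $\theta_*\le\theta$.

If $\theta_*<\theta$, then (3.1) and (2.1) give
$$c_t\max f\ge\min\{\sin(\theta-\theta_*),\sin\theta\}>0\qquad\text{for all }t>0,$$
which is impossible. Thus $\theta_*=\theta$. By Theorem A(1), the whole family $\varphi_t$ converges to $\varphi$ in $L^1$.

Apply Section 4 with $\beta=\alpha$, $h=t$ and a barrier with poles along $Z$. Proposition 6 and the higher estimates give convergence in $C^\infty_{\rm loc}(X\setminus Z)$. Proposition 5 with $v=\varphi$ gives the stated inequality, and hence $\liminf\varphi_t\ge\varphi$ everywhere. The sub-mean value inequality gives $\limsup\varphi_t\le\varphi$ everywhere. So $\varphi_t\to\varphi$ at every point.

Finally, let $\alpha=\chi+\tilde\chi$ with $\int G_n(\alpha)=0$, where $P(\chi_v)\le\theta$ for some $v\in C^2$ and $[\tilde\chi]$ is nef. Adding a Kähler form in $[\tilde\chi+t\omega]$ to $\chi_v$, and then smoothing $v$, shows that $[\alpha]$ is semistable.

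If $[\tilde\chi]$ is also big, each point of its ample locus has a neighbourhood on which some Kähler current $\tilde\chi+dd^c\rho$ is smooth. Then $v+\rho$ is a strict subsolution, so that point is not in $Z$. ∎

In Sun's setting, $v+U$ is a subsolution for every $\tilde\chi$-psh function $U\le0$. Hence $\varphi\ge U-C$. His corollary on bounded pluripotential solutions therefore also holds for all $n\ge2$ and all $\theta\in(0,\pi)$.
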